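\documentclass{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
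\numberwithin{equation}{section}

\title{Anderson Localization for Two-Dimensional Band Matrices\\ with General Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real symmetric random band matrices $H$ in two dimensions. The entries $H_{xy}$ are independent and vanish for $|x-y|>W$. Their laws are subject to mild conditions, which hold in the Gaussian case. We prove that for every band width $W$ the eigenvectors of $H$ are exponentially localized and that $H$ exhibits dynamical localization, uniformly in the size of the matrix. For Gaussian entries this holds in every bounded energy interval, and the operator on $\Z^2$ has pure point spectrum. Thus the quantum diffusion observed at intermediate times comes to a halt. The proof also yields an Ohm inequality on arbitrary graphs of bounded degree: the mean quantum conductance is at most a constant times the classical effective conductance.
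\end{abstract}

\section{Introduction}

Erd\H os and Knowles \cite{EK1,EK2} showed that a quantum particle governed by a $d$-dimensional random band matrix of band width $W$ diffuses for times $t\ll W^{d/3}$, uniformly in the size of the matrix, and they deduced a lower bound on the localization length. What happens at later times is expected to depend on the dimension. According to the scaling theory of localization \cite{AALR} and the $\sigma$-model description of band matrices \cite{FM}, diffusion persists if $d\ge3$ and $W$ is large. If $d\le 2$ it should eventually stop, however large $W$ is.

For $d=1$ this picture is established. Localization was proved by Schenker \cite{Sch}, and on the optimal scale $W^2$ by Drogin \cite{Dr}; the matching delocalization is due to Yau and Yin \cite{YY} and to Erd\H os and Riabov \cite{ER}. For $d=2$ the progress has been on lower bounds. For complex Gaussian block matrices the bulk localization length exceeds every power of $W$ \cite{DYYY}, and even $\exp(W^{1-\varepsilon})$ \cite{LY}. To our knowledge, localization of two-dimensional band matrices was known only in perturbative regimes, such as weak coupling between blocks \cite{PSSS}. In particular, the localization length in the bulk was not known to be finite.

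In this paper we prove that it is finite for every $W$, for real symmetric band matrices with a general band shape and a general class of entry distributions.

The closest earlier work is the preprint \cite{OAI}, which obtains pure point spectrum at every disorder for the nearest-neighbour Anderson model on $\Z^2$ with uniformly distributed potential. Our general framework appears there. One adds absorbing terms, called ports, to the diagonal, and regards the squared scattering amplitudes between them as the conductances of an electrical network. Replacing a port by a real Cauchy variable lowers the expected energy of this network. One then passes through a hierarchy of ever sparser ports, using rare resonant configurations to imitate Cauchy variables. These ideas have relatives in the voltage probes of B\"uttiker \cite{Bu}, in the Lloyd model \cite{Ll}, and in the monotonicity of the vertex-reinforced jump process \cite{Po}. We use no result of \cite{OAI}; everything we need from the framework is proved below.

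The resonant cells of \cite{OAI} are built for the lattice Laplacian with a uniform potential. A band matrix has no deterministic part, and its hopping terms are random and unbounded. We carry out each of the three main steps differently.

First, we obtain approximate Cauchy variables from a scaling invariance. Scattering depends on the row $x$ of $H-E$ only through the direction of its off-diagonal part $h$ and the ratio $(H_{xx}-E)/|h|^2$. This ratio has a polynomial tail even if all entries are Gaussian. It follows that a bounded number of steps of the hierarchy leads from a port density $L^{-c}$ to a box of side $L$ without ports.

Second, and this is the core of the paper, we show that in two dimensions one such step cannot increase the range of the network by more than a bounded factor, however many ports it removes (Proposition \ref{prop:range}). This is a general statement about symmetric scattering matrices. Its proof removes the ports in an adaptive order, always working on the port of least energy. As a result, the transmission through a large annulus tends to zero.

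Third, we show that these transmissions multiply over concentric annuli, with no loss depending on their size. This gives decay faster than any power, and hence exponential decay.

The paper is organized as follows. Section \ref{sec:setup} defines the model and Section \ref{sec:results} states the results. Section \ref{sec:networks} collects the algebra of scattering networks. In Section \ref{sec:comparison} we compare $H$ with networks having sparse ports and prove the Ohm inequality. Section \ref{sec:range} contains the estimate on the range, which is applied to an annulus in Section \ref{sec:annulus}. The proof of localization is completed in Section \ref{sec:proof}. Two arguments of a standard type are given in the appendices.

\subsubsection*{Conventions}
The positive constants $C,c$ may vary from line to line. They may depend on $W$ and on the parameters $\alpha,\beta,I$ of Section \ref{sec:setup}, but never on the size of the matrix or on the energy $E\in I$.

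\section{The setup}\label{sec:setup}

Fix $W\ge1$. Let $\Lambda$ be a finite subset of $\Z^2$ or of a torus $(\Z/N\Z)^2$, and let $|x-y|$ denote the (periodic) $\ell^\infty$-distance. We are given a graph on $\Lambda$ in which $x\sim y$ implies $0<|x-y|\le W$. Its degrees are bounded by $q:=(2W+1)^2$.

Let $H$ be a real symmetric matrix indexed by $\Lambda$. The entries $H_{xx}$ and $H_{xy}=H_{yx}$, $x\sim y$, are independent, and all other entries vanish. We fix a bounded interval $I\subset\R$ and assume that there are $\alpha,\beta>0$ with the following properties.
\begin{itemize}
\item[(A1)] For $x\sim y$ we have $\E H_{xy}^6\le\beta$, and the law of $H_{xy}$ dominates $\alpha$ times Lebesgue measure on $[-\alpha,\alpha]$.
\item[(A2)] The entry $H_{xx}$ has a Lipschitz density $\rho_x$ with $\rho_x(v)+|\rho_x'(v)|\le\beta(1+|v|)^{-4}$. Moreover, $\rho_x(v)\ge\alpha$ whenever $\operatorname{dist}(v,I)\le\alpha$.
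\end{itemize}
The entries need not be centred or identically distributed. The assumptions are inherited by every principal submatrix of $H$.

The main example is the real symmetric ensemble of \cite{EK2},
\begin{equation}\label{example}
H_{xy}=\sigma_{xy}A_{xy}\,,\qquad \sigma_{xy}^2=\text{const}\cdot f\bigl((x-y)/W\bigr)\,,
\end{equation}
where $f\ge0$ is even and compactly supported and $f(0)>0$. The $A_{xy}$ may be standard Gaussian, or have any common positive $C^1$ density which, together with its derivative, is $O(|v|^{-8})$. Then (A1) and (A2) hold for every bounded $I$. The same is true of the real Wegner orbital model.

\section{Results}\label{sec:results}

The spectrum of $H$ is almost surely simple. Denote by $u_\lambda$ the normalized eigenvector with eigenvalue $\lambda$.

\begin{theorem}\label{thm:main}
Let $W\ge1$ be arbitrary and assume (A1) and (A2). There are constants $C,c>0$, depending only on $W,\alpha,\beta,I$, such that for all $x,y\in\Lambda$ we have
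\begin{equation}\label{main1}
\sup_{E\in I}\E\bigl|(H-E)^{-1}_{xy}\bigr|^{1/12}\le C\ee^{-c|x-y|}
\end{equation}
and
\begin{equation}\label{main2}
\E\sup_{t\in\R}\bigl|\langle\delta_x,\ee^{-\ii tH}\mathbf 1_I(H)\delta_y\rangle\bigr|\le\E\sum_{\lambda\in I}|u_\lambda(x)u_\lambda(y)|\le C\ee^{-c|x-y|}\,.
\end{equation}
\end{theorem}

The quantity studied in \cite{EK1,EK2} is $\varrho(t,x):=\E|\langle\delta_x,\ee^{-\ii tH/2}\delta_0\rangle|^2$.

\begin{corollary}\label{cor}
Let $H$ be given by \eqref{example}, with any fixed $W$.
\begin{itemize}
\item[(i)] On the torus of side $N$ we have $\lim_{R\to\infty}\sup_N\sup_{t}\sum_{|x|>R}\varrho(t,x)=0$.
\item[(ii)] On $\Z^2$, almost surely $H$ has an orthonormal basis of exponentially decaying eigenvectors.
\end{itemize}
\end{corollary}

\begin{remark}
The localization length is conjectured to be $\exp(\Theta(W^2))$ in the bulk. Our proof shows that it is finite, but gives no useful bound on its growth with $W$. It also does not cover discrete entries or complex Hermitian matrices. The symmetry $H=H^\top$ is responsible for the sign in \eqref{starmesh} below.
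\end{remark}

Part of the proof uses no geometry. Let $H$ satisfy (A1) and (A2) on an arbitrary finite graph with degrees at most $q$. Attach leads to two disjoint sets of vertices $O_1,O_2$; that is, let $K$ be the matrix $H-E$ with the diagonal entries on $O_1\cup O_2$ replaced by $-\ii$.

\begin{theorem}\label{thm:ohm}
There is a constant $C$, depending only on $q,\alpha,\beta,I$, such that for $E\in I$
\[
\E\sum_{a\in O_1}\sum_{b\in O_2}|(K^{-1})_{ab}|^2\le C\min\Bigl\{\sum_{x\sim y}(\psi_x-\psi_y)^2:\ \psi|_{O_1}=1,\ \psi|_{O_2}=0\Bigr\}\,.
\]
\end{theorem}

Up to a factor $4$, the left-hand side is the mean Landauer conductance. From now on $E\in I$ is fixed.

\section{Scattering networks}\label{sec:networks}

The definitions of this section and Lemma \ref{lem:oneport} are essentially those of \cite[Section 3]{OAI}.

\subsection{Definitions}
A \emph{network} consists of a finite set of sites, a real symmetric matrix $K_0$ indexed by them, and a finite set of \emph{ports}. A port $a$ sits at a site, which we also call $a$, and has a strength $y_a>0$. Set
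\[
Y:=\sum_ay_a\delta_a\delta_a^\top\,,\qquad K:=K_0-\ii Y\,,\qquad G:=K^{-1}\,,\qquad S_{ab}:=\mathbf 1(a=b)+2\ii\sqrt{y_ay_b}\,G_{ab}\,.
\]
The matrix $S$ is indexed by the ports. With one exception in Section \ref{sec:proof}, a site carries at most one port. We call a site $x$ \emph{open} if $K_{xx}=-\ii$. By the Ward identity $\im G=G^*YG$, the matrix $S$ is unitary and $\|Y^{1/2}GY^{1/2}\|\le1$. Moreover, $S$ is symmetric.

A vector in the kernel of $K$ vanishes at all ports. Hence invertibility is preserved if we open a site, change the diagonal entry of a port within the open lower half-plane, or change the real entries between open sites. It is also preserved if we delete a site whose neighbours are all open, or attach such a site with nonzero diagonal entry. It is preserved almost surely if a diagonal entry is replaced by a random variable without atoms. All networks below are invertible for these reasons.

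The numbers $p_{ab}:=|S_{ab}|^2$ are symmetric and have row sums one. A \emph{voltage} is a function $\psi$ from the ports to a real Hilbert space. We define
\[
T_a:=\sum_{b\ne a}p_{ab}\,,\qquad m_a:=\sum_bp_{ab}(\psi_b-\psi_a)\,,\qquad e_a:=\sum_bp_{ab}|\psi_b-\psi_a|^2\,,\qquad\cE\equiv\cE(\psi):=\sum_ae_a\,,
\]
and call $\cE$ the \emph{energy}. Note that $|m_a|^2\le T_ae_a$. For a scalar voltage, viewed as a diagonal matrix,
\begin{equation}\label{trace}
\cE=\|[\psi,S]\|_\HS^2=2\tr\psi^2-2\tr(\psi S\psi S^*)\,.
\end{equation}
For vector-valued voltages such identities are summed over the components.

Suppose that $\psi$ is a function of the sites, and that all entries $K_{xy}\ne0$ with $\psi_x\ne\psi_y$ join open sites. Then $[\psi,G]=G[K,\psi]G$ gives
\begin{equation}\label{initial}
\cE(\psi)\le4\sum_{x,y}|K_{xy}|^2|\psi_x-\psi_y|^2\,.
\end{equation}

We shall use the a priori bound of Aizenman and Molchanov \cite{AM} in the following form.

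\begin{lemma}\label{lem:apriori}
Suppose that each of the sites $x,y$ either is open or has a diagonal entry whose real part is an independent variable with density at most $\beta$. Averaging over these entries only, we have $\E|G_{xy}|^{1/2}\le C$.
\end{lemma}
\begin{proof}
By Fatou's lemma we may assume $Y>0$. For $x=y$ use $G_{xx}=(K_{xx}-\Sigma)^{-1}$, where $\Sigma$ does not depend on $K_{xx}$ and $\im\Sigma\ge0$. For $x\ne y$ use Cauchy--Schwarz and $G_{xy}^2=G_{yy}(G_{xx}-G^{(y)}_{xx})$, where $G^{(y)}$ is the Green function with $y$ deleted.
\end{proof}

\subsection{Closing a port}
Let $x$ be a port and $r:=S_{xx}$. Replace the term $-\ii y_x$ in $K$ by $y_x\zeta$, where $\im\zeta\le0$, and denote the new quantities by primes. For real $\zeta$ the port disappears. Set
\begin{equation}\label{deft}
\omega:=\frac{\zeta+\ii}{\zeta-\ii}\,,\qquad t:=\frac{\omega}{1-\omega r}\,.
\end{equation}
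If $T_x=1-|r|^2$ vanishes, the other ports are unaffected, and we read all fractions with denominator $T_x$ as zero.

\begin{lemma}\label{lem:oneport}
For $a,b\ne x$ we have
\begin{equation}\label{update}
S'_{ab}=S_{ab}+tS_{ax}S_{xb}\,,\qquad p'_{xb}=\frac{1-|\omega|^2}{|1-\omega r|^2}\,p_{xb}\,.
\end{equation}
There is a number $\kappa$, independent of $\zeta$, such that $|\kappa|\le4e_x$ and
\begin{equation}\label{energychange}
\cE'-\cE=\re(\kappa t)-2|t|^2|m_x|^2\,.
\end{equation}
In particular, $|\cE'-\cE|\le8|t|e_x$.
\end{lemma}
\begin{proof}
Equation \eqref{update} is the rank-one resolvent formula. For \eqref{energychange} we may assume $\psi_x=0$. Insert \eqref{update} into \eqref{trace} and write $v:=S\delta_x$. We get $\kappa=-4v^\top\psi S^*\psi v$, and the quadratic term is $-2|t|^2(v^*\psi v)^2$. The last claim follows from $|t|T_x\le2$.
\end{proof}

To \emph{close} a port means to choose for $\zeta$ an independent standard Cauchy variable. The law obtained by closing several ports does not depend on their order. Under closing, $\omega$ is uniform on the unit circle, so that $\E t=0$ and $\E|t|^2=1/T_x$. Hence, for $a,b\ne x$,
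\begin{equation}\label{starmesh}
\E p'_{ab}=p_{ab}+\frac{p_{ax}p_{xb}}{T_x}\,,\qquad\E\cE'=\cE-\frac{2|m_x|^2}{T_x}\,.
\end{equation}
On average, closing is the star-mesh transformation of electrical networks.

\subsection{Halving a port}
When $T_x$ is small, \eqref{starmesh} is dominated by rare resonances. We therefore break a closing into gentler steps. Let $\omega_0:=\bar r/(3|r|)$, with $\omega_0:=1/3$ if $r=0$. The Poisson kernel $P(\omega):=(1-|\omega_0|^2)/|\omega-\omega_0|^2$ is at most $2$ on the unit circle. To \emph{halve} the port $x$ means the following. With probability $1/2$ we take $\omega=\omega_0$, and the port remains. Otherwise we draw $\omega$ from the unit circle with density $2-P$ relative to the uniform law, and the port disappears.

\begin{lemma}\label{lem:halving}
\begin{itemize}
\item[(i)] Halving $x$, and then closing it if it remains, has the same law as closing $x$.
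\item[(ii)] The mean change of each $p_{ab}$, $a\ne b$, under halving is $\lambda$ times its mean change under closing, where $T_x/4\le\lambda\le T_x$. In particular, $\E\cE'\le\cE-|m_x|^2/2$.
\item[(iii)] If $|\psi_a|=1$ for all $a$, then $\E(D+\cE')^2\le(D+\cE)^2$ for every $D\ge C_1:=2000$.
\end{itemize}
\end{lemma}
\begin{proof}
Closing the port after the choice $\omega=\omega_0$ produces a Cauchy variable $\zeta$ whose image $\omega$ has density $P$. This gives (i).

By \eqref{update} we have $\E p'_{xb}=(1-\lambda)p_{xb}$, where
\[
\lambda=1-\frac4{(3-|r|)^2}=T_x\,\frac{5-|r|}{(3-|r|)^2(1+|r|)}\in[T_x/4,T_x]\,.
\]
The ratios $p_{xb}/T_x$ do not change. Thus a subsequent closing adds $(1-\lambda)p_{ax}p_{xb}/T_x$ to the mean of $p_{ab}$, and (ii) follows from (i).

For (iii), let $|\omega|=1$ and $\tilde\omega:=3\omega\bar\omega_0$. Then $|\omega-\omega_0|^2=4/9+|1-\tilde\omega|^2/3$, so that
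\[
2-P(\omega)\le\tfrac32|1-\tilde\omega|^2\le6|1-\omega r|^2\,.
\]
Hence $\E|t|^2\le6$ and $\E(\cE'-\cE)^2\le384e_x^2$. On the other hand $|m_x|\ge-\langle m_x,\psi_x\rangle=e_x/2$, so that $\E(\cE'-\cE)\le-e_x^2/8$. The claim follows.
\end{proof}

\section{Comparison with sparse ports}\label{sec:comparison}

Throughout this section the constants depend on the graph only through $q$. Let $A$ be a set of sites and $\cX\subset A$ a set of \emph{centres}. Write $\cN(x)$ for the set of neighbours of $x$, and $\cN[x]:=\cN(x)\cup\{x\}$. We assume the following.
\begin{itemize}
\item[(G)] No two centres are adjacent, and each has a neighbour. Each site of $A\setminus\cX$ is adjacent to a centre. Each neighbour of a centre lies in $A$ or is open.
\end{itemize}
The \emph{variable} at $y\in A\setminus\cX$ is $K_{yy}$. The variable at a centre $x$ is the pair $(h,K_{xx})$, where $h:=(K_{xy})_{y\sim x}$. We shall give these variables various product laws. The rest of the network is arbitrary, and may be random as long as it is independent of them. The voltage $\psi$ is deterministic and is defined at all sites of each $\cN[x]$, whether or not they carry ports. We set
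\[
\cD_x:=\sum_{y\sim x}|\psi_y-\psi_x|^2\,,\qquad\cD:=\sum_{x\in\cX}\cD_x\,.
\]

\subsection{Approximate Cauchy variables}
At each site, let $\rho$ denote the \emph{true law} of the variable, that is, its law for $K=H-E$. At a non-centre and for $0\le\eta\le1$, let $\rho^\eta$ be the law of $H_{yy}-E-\ii\eta$. Let $\bar\rho^\eta$ be obtained from $\rho^\eta$ by closing the port.

At a centre we need three more laws. In each of them $h$ is uniform on the unit sphere and independent of $K_{xx}$.
\begin{itemize}
\item Under $\sP$ we have $K_{xx}=-\ii$.
\item Under $\sC$ the entry $K_{xx}$ is standard Cauchy. Thus closing turns $\sP$ into $\sC$.
\item The law $\sC_\tau$, for $\tau\le1/3$, is obtained from $\sC$ by replacing values $|K_{xx}|>1/\tau$ with a uniform variable on $[2,3]$.
\end{itemize}

If $K_{xx}$ is real, the Green function at the other sites depends on $(h,K_{xx})$ only through $hh^\top/K_{xx}$. We therefore identify $(h,K_{xx})$ with $(h/|h|,v)$, where $v:=K_{xx}/|h|^2$. Let $x$ have degree $k\le q$. By (A1), (A2) and polar coordinates, the true law of $(h/|h|,v)$ has a component with density
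\[
c\int_0^\alpha\mathbf 1(s^2|v|\le\alpha)\,s^{k+1}\,\dd s\ \ge\ c(1+|v|)^{-1-k/2}\,.
\]
Hence $\rho\ge c\tau^{q/2}\sC_\tau$, and there is a constant $\tau_0>0$ such that
\begin{equation}\label{domination}
\rho\ge\tau^q\,\sC_\tau\qquad(\tau\le\tau_0)\,.
\end{equation}

\subsection{A local estimate}
We call the following laws \emph{admissible}. At a non-centre they are the point mass $\delta_{-\ii}$ and the laws $\rho^\eta$, $\bar\rho^\eta$. At a centre they are $\rho$, $\sP$, $\sC$, and any law under which $|h|=1$ and $K_{xx}$ is real with $|K_{xx}|\ge1$.

Fix a centre $x$ and freeze everything except the variables in $\cN[x]$. Let $O$ be the set of ports outside $\cN[x]$. The \emph{reference network} is obtained by deleting $x$ and opening all its neighbours. Denote its energy by $\cE_*$, and define, in the reference network,
\[
e_*:=\cD_x+\sum_{y\sim x}\sum_{b\in O}p_{yb}|\psi_b-\psi_x|^2\,.
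\]

\begin{lemma}\label{lem:local}
Let the variables in $\cN[x]$ be independent with admissible laws.
\begin{itemize}
\item[(i)] We have $|\E\cE-\cE_*|\le Ce_*$. If $|\psi|\le1$, then also $|\cE-\cE_*|\le C$ and $\E(\cE-\cE_*)^2\le Ce_*$.
\item[(ii)] Replacing $\bar\rho^\eta$ by $\rho$ at one neighbour of $x$ changes $\E\cE$ by at most $C\eta^{1/2}e_*$.
\item[(iii)] If the law at $x$ is $\sP$, then $e_*\le C(\cD_x+\E e_x)$.
\end{itemize}
\end{lemma}
\begin{proof}
Abbreviate $\cN=\cN(x)$. Let $\hat e$ be $\cD_x$ plus the sum of $e_a$ over the ports in $\cN[x]$. In the reference network $\hat e\le Ce_*$. We build the actual network from the reference network in two steps.

\emph{Step 1.} Attach $x$ with its vector $h$. If the law at $x$ is $\rho$, $\sP$ or $\sC$, take $K_{xx}=-\ii$; otherwise give $K_{xx}$ its actual value. Since $|K_{xx}|\ge1$, the effect on the other sites is to add to $K_{\cN\cN}$ a matrix $X$ with $\|X\|\le|h|^2$. The sites of $\cN$ are open, so that $\|G'_{\cN\cN}\|\le1$. For $b\in O$ we have
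\[
G'_{\cN b}=(1-G'_{\cN\cN}X)G_{\cN b}\,,\qquad G'_{xb}=-h\cdot G'_{\cN b}/K_{xx}\,,
\]
and therefore $\hat e'\le C(1+|h|^6)e_*$. Moreover, $S'_{OO}=S_{OO}+S_{O\cN}X'S_{\cN O}$ with $\|X'\|\le\|X\|+\|X\|^2$.

Subtract $\psi_x$ from $\psi$. Setting $\psi$ to zero on $\cN[x]$ changes the energy of any network by at most $C\hat e$. For the resulting voltage, \eqref{trace} involves only $S_{OO}$, and the two energies differ by at most $C\|X'\|\|\psi S_{O\cN}\|_\HS^2$. Hence Step 1 changes $\cE$ by at most $C(1+|h|^6)e_*$.

Whatever the values of the variables in $\cN[x]$, the block $S_{OO}$ differs from its reference value by a matrix of rank at most $q$ and norm at most $2$. Thus the same argument gives $|\cE-\cE_*|\le C$ if $|\psi|\le1$.

\emph{Step 2.} One at a time, replace the entries $-\ii$ in $\cN[x]$ by their actual values $\zeta$. Consider such a replacement at a site $y$. With $\Sigma:=\ii(1+r)/(1-r)$, which lies in the upper half-plane, \eqref{deft} reads
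\[
2\ii t=\frac{(\zeta+\ii)^2}{\zeta-\Sigma}-(\zeta+\ii)\,.
\]
By (A2), the product of $\rho_y$ with a quadratic polynomial lies in the Sobolev space $H^1(\R)$. By Fourier transformation and Cauchy--Schwarz, the Stieltjes transform of such a function is bounded and $\frac12$-H\"older continuous in the upper half-plane. Hence under $\rho^\eta$ we have $|\E t|\le C$, and $\E t$ differs from its value under $\rho$ by $O(\eta^{1/2})$, uniformly in $r$. Since $t$ is bounded and analytic in $\zeta$, it has the same mean under $\bar\rho^\eta$ as under $\rho^\eta$. For Cauchy $\zeta$ the mean is zero.

Both $T_y|t|^2$ and $(1-|\omega|^2)/|1-\omega r|^2$ are at most $1+2\re(rt)$, and so have bounded means. Lemma \ref{lem:oneport} now gives $|\E\cE'-\cE|\le Ce_y$ and $\E e_y'\le Ce_y$. If $|\psi|\le1$, then $e_y\le4T_y$, and we also get $\E(\cE'-\cE)^2\le Ce_y$. For the other ports $a$ in $\cN[x]$ and $b\ne y$ we use
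\[
p'_{ab}\le2p_{ab}+2T_y|t|^2p_{yb}\,,\qquad|\psi_a-\psi_b|^2\le2|\psi_y-\psi_b|^2+C\cD_x\,,
\]
and find $\E\hat e'\le C\hat e$. There are at most $q+1$ replacements, and (i) follows.

For (ii), treat the neighbour in question last. For real $\zeta$ we have $T_y|t|^2=1+2\re(rt)$, so that \eqref{energychange} is a constant plus $\re(\kappa't)$ with $|\kappa'|\le8e_y$. Now use the estimate on $\E t$.

For (iii), let $G^{(x)}$ be the Green function of the actual network with $x$ deleted. By Lemma \ref{lem:apriori} and (A2), with probability at least $1/2$ we have $\|G^{(x)}_{\cN\cN}\|\le C$ and $|K_{yy}|\le C$ for all $y\in\cN$. This event does not depend on $h$. On it, the resolvent identity gives $|G^{\rm ref}_{\cN b}|\le C|G^{(x)}_{\cN b}|$ for $b\in O$, while
\[
p_{xb}=\frac{4y_b|h\cdot G^{(x)}_{\cN b}|^2}{|\ii+h\cdot G^{(x)}_{\cN\cN}h|^2}\ge cy_b|h\cdot G^{(x)}_{\cN b}|^2\,.
\]
Average over $h$, multiply by $|\psi_b-\psi_x|^2$, and sum over $b$.
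\end{proof}

We say that a signed measure has \emph{weight} at most $\varepsilon$ if it is a linear combination of admissible laws whose coefficients have $\ell^1$-norm at most $\varepsilon$. For instance, $\sC-\sC_\tau$ has weight at most $2\tau$. Set $\Phi:=(C_1+\cD+\cE)^2$.

\begin{lemma}\label{lem:interpolation}
Let $\mu,\mu'$ be two product laws. Suppose that at each non-centre both are mixtures of admissible laws, and that at each centre both have weight at most $10$ and dominate $\nu\sP$. Suppose that at each site their difference has weight at most $\varepsilon$. Then
\begin{equation}\label{interp}
|\E_{\mu'}\cE-\E_\mu\cE|\le(\ee^{C\varepsilon/\nu}-1)(\E_\mu\cE+\cD)\,.
\end{equation}
If $|\psi|\le1$, then also $\E_{\mu'}\Phi\le\ee^{C\varepsilon/\nu}\E_\mu\Phi$. Moreover, \eqref{interp} holds with $\varepsilon=\eta^{1/2}$ if instead $\mu'$ arises from $\mu$ by replacing $\bar\rho^\eta$ with $\rho$.
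\end{lemma}
\begin{proof}
Interpolate linearly between the two laws at every site, with parameter $s\in[0,1]$. The derivative of $\E_s\cE$ is a sum over the sites of $A$. Estimate the term of a site by Lemma \ref{lem:local} (i) or (ii), applied at a centre $x$ equal or adjacent to it. The term $\cE_*$ cancels, because the difference of the laws has total mass zero. By Lemma \ref{lem:local} (iii) we get
\[
|\partial_s\E_s\cE|\le C\varepsilon\sum_{x\in\cX}\E_se_*\le\frac{C\varepsilon}\nu\sum_{x\in\cX}\E_s\bigl[\mathbf 1(x\text{ is open})(\cD_x+e_x)\bigr]\le\frac{C\varepsilon}\nu(\cD+\E_s\cE)\,.
\]
For $\Phi$, Lemma \ref{lem:local} (i) gives the same bound with $e_*$ multiplied by $C_1+\cD+\cE_*$. This factor is at most $C\Phi^{1/2}$ for all values of the variables in $\cN[x]$. Hence $|\partial_s\E_s\Phi|\le C(\varepsilon/\nu)\E_s\Phi$. Gr\"onwall's lemma concludes the proof.
\end{proof}

\subsection{The hierarchy}\label{sec:hierarchy}
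Define $\tau_{j+1}:=\tau_j^{1+1/(2q)}$ and $\nu_j:=\tau_j^q$, so that $\nu_{j+1}=\nu_j\tau_j^{1/2}$. Let $\mu_j^\eta$ be the product of the laws
\[
\rho+\nu_j(\sP-\sC_{\tau_j})\quad\text{at centres}\,,\qquad(1-\nu_j\tau_j)\rho^\eta+\nu_j\tau_j\,\delta_{-\ii}\quad\text{at non-centres}\,.
\]
By \eqref{domination} these are probability measures. Let $\mu_{\rm in}$ be the product of $\sP$ at centres and $\delta_{-\ii}$ at non-centres.

We pass from $\mu_j^\eta$ to $\mu_{j+1}^\eta$ in two stages.
\begin{itemize}
\item[(a)] Close each open centre independently with probability $1-\nu_{j+1}/\nu_j$. The law at a centre becomes $\rho+\nu_{j+1}\sP+(\nu_j-\nu_{j+1})\sC-\nu_j\sC_{\tau_j}$.
\item[(b)] Add $\nu_{j+1}(\sC-\sC_{\tau_{j+1}})-\nu_j(\sC-\sC_{\tau_j})$ to the law at each centre, and $(\nu_j\tau_j-\nu_{j+1}\tau_{j+1})(\rho^\eta-\delta_{-\ii})$ to the law at each non-centre. Here Lemma \ref{lem:interpolation} applies with $\varepsilon/\nu=C\nu_j\tau_j/\nu_{j+1}=C\tau_j^{1/2}$.
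\end{itemize}

\begin{proposition}\label{prop:ohm}
For all $j$ and $\eta$ we have $\E_{\mu_j^\eta}\cE\le C(\E_{\mu_{\rm in}}\cE+\cD)$, and the same bound holds under the true law. If $|\psi|=1$, then also $\E_{\mu_j^\eta}\Phi\le C\,\E_{\mu_{\rm in}}\Phi$.
\end{proposition}
\begin{proof}
Lemma \ref{lem:interpolation} with $\varepsilon=20$ and $\nu=\nu_0$ leads from $\mu_{\rm in}$ to $\mu_0^\eta$. A port may be closed by halving it until it disappears. Hence, by Lemma \ref{lem:halving}, stage (a) increases neither $\E\cE$ nor, if $|\psi|=1$, $\E\Phi$. The losses in the stages (b) have a bounded product, since $\sum_j\tau_j^{1/2}<\infty$. Finally, as $j\to\infty$ the law $\mu_j^0$ tends to the true law in total variation, and $\cE$ is bounded for a fixed graph and voltage.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ohm}]
Discard isolated vertices. Let $A$ be the complement of $O_1\cup O_2$, and let $\cX$ be a maximal independent subset of $A$. Then (G) holds. Apply Proposition \ref{prop:ohm} and bound $\E_{\mu_{\rm in}}\cE$ by \eqref{initial}.
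\end{proof}

\section{The range of a network}\label{sec:range}

Here we consider a sequence of random networks indexed by a length $L\to\infty$. Limits are taken along a fixed nonprincipal ultrafilter, which saves us from passing to subsequences. We abbreviate
\[
\avg X:=\lim_LL^{-2}\,\E X\,.
\]
Each port has a position in $\Z^2$, and for each $L$ the number of ports is bounded. A random set of ports in $\{|x|\le11L\}$ is \emph{marked}. Unless another voltage is specified, $\cE$, $e_a$ and $m_a$ refer to
\[
\varphi(x):=\min\{L,(|x|-4L)_+\}\,.
\]
We split the energy into the contributions of short and long jumps. For $R>0$ set
\[
k_R(\Delta):=\frac{\Delta^2}{1+\Delta^2/R^2}\,,\qquad z_a:=\sum_bp_{ab}\,k_R(\varphi_b-\varphi_a)\,,\qquad\theta_a:=e_a-z_a\,,\qquad\Theta_R:=\sum_a\theta_a\,.
\]
The tail $\Theta_R$ is decreasing in $R$. Since
\begin{equation}\label{negtype}
k_R(\Delta)=\frac{R^2}2\int_0^\infty\ee^{-v}|\ee^{\ii v\Delta/R}-1|^2\,\dd v\,,
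\end{equation}
we have $\Theta_R=\cE(\varphi)-\cE(\psi^R)$ for a voltage $\psi^R$ satisfying $|\psi^R_a-\psi^R_b|^2=k_R(\varphi_a-\varphi_b)$.

\begin{definition}
The sequence is \emph{short-ranged} if $\lim_{M\to\infty}\avg{\Theta_{M\sqrt L}}=0$. It is \emph{regular} if there is a constant $C_0$ such that
\[
\E\bigl(C_1+\cE(\psi)\bigr)^2\le C_0\Bigl(1+\sum_{|x-y|=1}|\psi_x-\psi_y|^2\Bigr)^2
\]
for every map $\psi$ from $\Z^2$ to the unit sphere of $\R^3$ that is constant on $\{|x|\le2L\}$.
\end{definition}

\begin{proposition}\label{prop:range}
If the sequence is regular and short-ranged, then it is still short-ranged after all marked ports have been closed.
\end{proposition}

In the rest of this section the constants may depend on $C_0$.

\subsection{Sketch of the argument}
The final law does not depend on the order in which the ports are treated. We first halve the marked ports of small energy until all remaining ones have $e_x\ge s^2$. This creates almost no jumps much longer than $s$. In two dimensions a square of side comparable to $s$ has bounded conductance, and so it now contains boundedly many marked ports. An algebraic identity shows that closing such a group lowers a certain supermartingale $V$ by a definite amount. Since $V\ge0$, this cannot happen at every scale. Hence there is a scale $s$ at which almost no marked ports remain, and closing these is harmless.

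\subsection{Reductions}
A \emph{reduction} is a sequence of halvings of marked ports, in which the next port and the decision to stop may depend on the past and on additional randomness. The expected number of steps is at most twice the number of marked ports. By Lemma \ref{lem:halving}, closing some marked ports is a reduction, and a reduction does not affect the law obtained by finally closing all marked ports. Moreover, reductions preserve regularity with the same $C_0$.

We record three consequences of regularity. Let $Q$ be a square of side $1\le\ell\le L/10$ that meets $\{|x|\ge5L/2\}$, and set $Z_Q:=\sum_{a\in Q}\sum_bp_{ab}\min\{1,|a-b|^2/\ell^2\}$. Then
\begin{equation}\label{regular}
\E\cE\le CL^2\,,\qquad\E\sum_{|a|\le3L}\ \sum_{|b|\ge4L}p_{ab}\le C\,,\qquad\E Z_Q^2\le C\,.
\end{equation}
For the first bound take $\psi=\ee^{\ii\varphi/L}$. For the second take the same function with $4L$ replaced by $3L$. For the third, map the Euclidean disc of radius $2\ell$ around the centre of $Q$ radially onto the sphere, with polar angle proportional to the radius, and send its complement to the south pole. Then $|\psi_a-\psi_b|\ge c\min\{1,|a-b|/\ell\}$ for $a\in Q$. These maps have bounded Dirichlet sums because the dimension is two.

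Define
\[
V:=2\cE-\sum_{b\text{ unmarked}}e_b\in[\cE,2\cE]\,,\qquad w_x:=\sum_{b\text{ unmarked}}p_{xb}\,.
\]
By \eqref{starmesh}, closing a marked port $x$ changes the mean of $\sum_{b\text{ unmarked}}e_b$ by
\[
\frac1{T_x}\sum_{b\text{ unmarked}}p_{xb}\bigl(e_x+2m_x(\varphi_x-\varphi_b)\bigr)\ge\frac{w_xe_x-2|m_x|\sqrt{w_xe_x}}{T_x}\ge\frac{w_xe_x/2-2m_x^2}{T_x}\,.
\]
Since $T_x\le1$, we get
\begin{equation}\label{loss}
V-\E V'\ge2m_x^2+w_xe_x/2\,.
\end{equation}
By Lemma \ref{lem:halving} (ii), $V$ is a supermartingale along every reduction.

\subsection{Removal of the ports of small energy}

\begin{lemma}\label{lem:sparsify}
For each $s>0$ there is a reduction after which all remaining marked ports satisfy $e_x\ge s^2$, and which increases $\E\Theta_R$ by at most $C(s/R)\,\E\cE$ for every $R\ge s$.
\end{lemma}
\begin{proof}
Always halve a marked port with the smallest $e_x$, and stop when none with $e_x<s^2$ is left. Let $\xi=2^{-k}s^2$, where $k\ge1$. A step with $\xi\le e_x<2\xi$ cannot occur before the first time at which all marked ports have energy at least $\xi$. At that time there are at most $\cE/\xi$ of them, so the expected number of such steps is at most $2\,\E\cE/\xi$. Summing over $k$, and using Lemma \ref{lem:halving} (ii) for the second bound, we get
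\begin{equation}\label{sums}
\E\sum_{\rm steps}e_x^2\le8s^2\,\E\cE\,,\qquad\E\sum_{\rm steps}m_x^2\le2\,\E\cE\,.
\end{equation}
By \eqref{negtype} and Taylor expansion,
\[
2|m_x(\psi^R)|^2\le R^2\int_0^\infty\ee^{-v}\Bigl(\frac{v|m_x|}R+\frac{v^2e_x}{2R^2}\Bigr)^2\dd v=2m_x^2+\frac{6|m_x|e_x}R+\frac{6e_x^2}{R^2}\,.
\]
One step changes the mean of $\Theta_R$ by $(\lambda/T_x)(2|m_x(\psi^R)|^2-2m_x^2)$, where $\lambda\le T_x$. The claim follows from \eqref{sums} and Cauchy--Schwarz.
\end{proof}

\subsection{Closing a bounded group of ports}
For a set $U$ of marked ports, define
\[
e(U):=\sum_{x\in U}e_x\,,\qquad z(U):=\sum_{x\in U}z_x\,,\qquad o(U):=\sum_{x\in U}\ \sum_{b\notin U\text{ marked}}p_{xb}\,.
\]
Let $\Gamma(U)^2$ be the mean decrease of $V$ when all ports of $U$ are closed.

\begin{lemma}\label{lem:block}
If $|U|\le n_0$, then
\[
z(U)\le2R\sqrt{o(U)e(U)}+Cn_0^3\,\Gamma(U)\bigl(R+\sqrt{e(U)}\bigr)\,.
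\]
\end{lemma}
\begin{proof}
Write $\Gamma=\Gamma(U)$ and let $b\in U$. The ports of $U$ may be closed in any order. Hence \eqref{loss} gives $w_be_b\le2\Gamma^2$. It also gives $\E|m'_b|\le\Gamma$, where $m_b'$ is computed after closing any subset of $U\setminus\{b\}$.

Set $B:=S^*\varphi S-\varphi$, so that $SB=[\varphi,S]$ and $B_{bb}=m_b$. We claim that
\begin{equation}\label{triple}
|S_{xb}S_{bc}B_{cx}|\le27\,\Gamma\qquad(x,b,c\in U,\ x\ne b)\,.
\end{equation}
Close a set $J\subset U\setminus\{b\}$, with phases $\Omega=\operatorname{diag}(\omega_a)_{a\in J}$. Let $v$ be the vector supported on $J\cup\{b\}$ with $v_b=1$ and $v_a=\omega_a(Sv)_a$ for $a\in J$. By \eqref{update} we have $S'_{ab}=(Sv)_a$ for $a\notin J$. Since $|v_a|=|(Sv)_a|$ on $J$, it follows that $m_b'=v^*Bv$.

By Cramer's rule, $\tilde v:=\det(1-\Omega S_{JJ})\,v$ is affine in each $\omega_a$. Its constant term is $\delta_b$, and the coefficient of $\omega_a$ is $v^a:=S_{ab}\delta_a-S_{aa}\delta_b$. All Fourier coefficients of $\tilde v^*B\tilde v$ are bounded by $4^{|J|}\E|m_b'|\le4^{|J|}\Gamma$. We use three choices of $J$.
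\begin{itemize}
\item For $J=\emptyset$ we get $|B_{bb}|\le\Gamma$.
\item For $J=\{x\}$ the coefficient of $\omega_x$ is $S_{xb}B_{bx}-S_{xx}B_{bb}$. Hence $|S_{xb}B_{bx}|\le5\Gamma$.
\item For $J=\{x,c\}$ the coefficient of $\omega_x\bar\omega_c$ is
\[
(v^c)^*Bv^x=\bar S_{cb}S_{xb}B_{cx}-\bar S_{cb}S_{xx}B_{cb}-\bar S_{cc}S_{xb}B_{bx}+\bar S_{cc}S_{xx}B_{bb}\,.
\]
Hence $|S_{cb}S_{xb}B_{cx}|\le(16+5+5+1)\Gamma$.
\end{itemize}
These bounds prove \eqref{triple} for $c=x$, for $c=b$, and for distinct $x,b,c$, respectively.

Next, define
\[
F_{bx}:=\frac{\Delta}{1+\Delta^2/R^2}\,S_{bx}=R\int_0^\infty\ee^{-v}\sin(v\Delta/R)\,S_{bx}\,\dd v\,,\qquad\Delta=\varphi_b-\varphi_x\,.
\]
The second expression writes $F$ in terms of the unitary matrices $\ee^{\pm\ii v\varphi/R}S\ee^{\mp\ii v\varphi/R}$, and shows that $\|F\|\le R$. Moreover, $|F_{bx}|\le\min\{R,|\Delta|\}|S_{bx}|$. Let $P$, $P_1$ and $P_2$ project onto $U$, the other marked ports, and the unmarked ports. Then
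\[
z(U)=\tr\bigl(PF^*(P_1+P_2)[\varphi,S]P\bigr)+\tr\bigl(PF^*PS(P+P_1+P_2)BP\bigr)\,.
\]
Since $\|BP\|_\HS^2=e(U)$ and $\|PSP_1\|_\HS^2=o(U)$, each of the two terms containing $P_1$ is at most $R\sqrt{o(U)e(U)}$. The first term containing $P_2$ is at most $R\sum_{x\in U}\sqrt{w_xe_x}\le2n_0R\Gamma$. For the second we use
\[
\|PF^*PSP_2\|_\HS\le\sum_{b\in U}\sqrt{e_bw_b}\le2n_0\Gamma\,.
\]
The remaining term is at most $27n_0^3R\Gamma$, by \eqref{triple}.
\end{proof}

We shall apply this to many groups at once.

\begin{lemma}\label{lem:half}
Fix a network and $k\ge1$ disjoint sets $U$ of at most $n_0$ marked ports each. Order them uniformly at random and close the first $\lceil k/2\rceil$. Let $\sum'$ run over the closed sets, each quantity being evaluated just before its set is closed. Then
\[
\E\sum\nolimits'e(U)\le2\cE\,,\qquad\E\sum\nolimits'o(U)\le\sum o(U)\,,\qquad\E\sum\nolimits'z(U)\ge\frac12\sum\bigl(z(U)-R^2o(U)\bigr)\,.
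\]
Moreover, the mean of $\Theta_R$ grows at most by a factor depending only on $n_0$.
\end{lemma}
\begin{proof}
Each closed set is chosen uniformly among at least $k/2$ remaining ones, and $\cE$ is a supermartingale. This gives the first bound.

Let $x\in U$, and let $b$ be in $U$ or unmarked. By \eqref{starmesh}, the mean of $p_{xb}$ does not decrease while other sets are closed. The sum of these $p_{xb}$ is $|U|-o(U)$, and their initial contribution to $z(U)$ is at least $z(U)-R^2o(U)$. This gives the other two bounds.

The kernel $\tilde k(\Delta):=\Delta^4/(R^2+\Delta^2)$ of $\Theta_R$ satisfies $\tilde k(\Delta+\Delta')\le16(\tilde k(\Delta)+\tilde k(\Delta'))$. Hence the terms that \eqref{starmesh} adds to $\Theta_R$ on closing $x$ sum to at most $32\theta_x$. Closing $U$ therefore adds at most $33^{n_0}\sum_{x\in U}\theta_x$ on average. Thus each of the at most $k$ steps multiplies $\E\Theta_R$ by at most $1+2\cdot33^{n_0}/k$.
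\end{proof}

\subsection{Proof of Proposition \ref{prop:range}}
Let $V_*\ge0$ be the infimum of $\avg V$ over all sequences of reductions whose result is short-ranged. Fix a small $\delta>0$, and set $n_0:=\lceil\delta^{-9}\rceil$ and $\sigma:=\delta^4n_0^{-6}$. Choose such a sequence with $\avg V\le V_*+\sigma$. Then choose $M$ so that $s:=M\sqrt L$ satisfies $\avg{\Theta_s}\le\delta$.

Continue with the reduction of Lemma \ref{lem:sparsify}. The result is short-ranged and satisfies
\begin{equation}\label{state}
\avg V\le V_*+\sigma\,,\qquad\avg{\Theta_{\kappa s}}\le\delta+C/\kappa\quad(\kappa\ge1)\,.
\end{equation}
Let $n$ be the number of remaining marked ports. Each of them has $e_x\ge s^2$, so that $\E n\le CL^2/s^2$. We claim that in fact
\begin{equation}\label{few}
\avg{s^2n}\le C\delta\,.
\end{equation}

This implies the proposition. Indeed, by \eqref{starmesh}, closing a port $x$ increases the mean of $\Theta_R$ by at most $2|m_x(\psi^R)|^2/T_x\le2R^2$. After closing all marked ports we therefore have $\avg{\Theta_{\kappa s}}\le\delta+C/\kappa+C\kappa^2\delta$. This is $O(\delta^{1/3})$ for $\kappa=\delta^{-1/3}$, and $\delta$ is arbitrary.

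To prove \eqref{few}, set $R:=s/\delta$ and $\ell:=\lceil s/\delta^4\rceil$. Then $\avg{\Theta_R}\le C\delta$. Tile $\Z^2$ by squares of side $\ell$, and group the marked ports into sets $U$ according to their square. At most $CL^2/\ell^2$ squares are relevant. Call a square, and its set $U$, \emph{outer} if the square meets $\{|x|>3L\}$.

A random shift of the tiling separates $x$ from $b$ with probability at most $2\min\{1,|x-b|/\ell\}$. By Cauchy--Schwarz and \eqref{regular}, we may therefore fix the shift so that
\begin{equation}\label{leak}
\E\sum_{U\text{ outer}}o(U)\le C(\E n)^{1/2}\frac L\ell\le\frac{C\delta^4L^2}{s^2}\,.
\end{equation}
We now count the marked ports in three classes, using $s^2\le z_x+\theta_x$.

\emph{Ports in squares that are not outer.} They satisfy $|x|\le3L$ and $z_x\le R^2\sum_{|b|\ge4L}p_{xb}$. By \eqref{regular}, the mean of $\sum z_x$ over these ports is $O(R^2)=o(L^2)$. Hence they contribute at most $\avg{\Theta_R}$ to \eqref{few}.

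\emph{Ports in outer sets with $|U|>n_0$.} Let $Q$ be the square of $U$. If $z_x\ge s^2/2$, then $x$ contributes at least $s^2/(2\ell^2)$ to $Z_Q$, because $\varphi$ is $1$-Lipschitz and $R\le\ell$. So there are at most $C\delta^{-8}Z_Q$ such ports in $U$, and all others have $\theta_x\ge s^2/2$. One of the two kinds makes up at least half of $U$. Therefore
\[
|U|\le\frac4{s^2}\sum_{x\in U}\theta_x+\frac{C\delta^{-16}Z_Q^2}{n_0}\,.
\]
By \eqref{regular}, these sets contribute at most $4\avg{\Theta_R}+C\delta^{-8}/n_0\le C\delta$ to \eqref{few}.

\emph{Ports in outer sets with $1\le|U|\le n_0$.} Apply the reduction of Lemma \ref{lem:half} to these sets. Its result is short-ranged, and so has $\avg V\ge V_*$. By \eqref{state} this means $\avg{\sum'\Gamma(U)^2}\le\sigma$. The number of sets is at most $n$. Lemmas \ref{lem:block} and \ref{lem:half}, \eqref{leak} and Cauchy--Schwarz now give
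\[
\Bigl\langle\sum z(U)\Bigr\rangle\le\Bigl\langle R^2\sum o(U)\Bigr\rangle+2\Bigl\langle\sum\nolimits'z(U)\Bigr\rangle\le C\delta^2+C\delta+Cn_0^3\sigma^{1/2}\delta^{-1}\le C\delta\,.
\]
Hence this class also contributes at most $C\delta$. This proves \eqref{few} and the proposition. \qed

\section{Transmission through an annulus}\label{sec:annulus}

We return to the matrix $H$. Assume that $0\in\Lambda\subset\Z^2$, and that the graph is connected and has at least two vertices. Fix a maximal independent set $\cX_0\subset\Lambda$, and define
\[
\Lambda(L):=\Lambda\setminus\bigcup_{x\in\cX_0,\ |x|>L}\cN[x]\,.
\]
This set contains $\Lambda\cap\{|x|\le L-W\}$ and is contained in $\{|x|\le L+W\}$. Let
\[
K^L_{xy}:=\begin{cases}(H-E)_{xy}&\text{if $x\in\Lambda(L)$ or $y\in\Lambda(L)$}\,,\\-\ii\,\mathbf 1(x=y)&\text{otherwise}\,.\end{cases}
\]
Denote by $G^L$ its inverse and by $\cF_L$ the $\sigma$-algebra it generates.

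We condition on $\cF_L$ and apply Section \ref{sec:comparison} to $K^{10L}$, with $A:=\Lambda(10L)\setminus\Lambda(L)$ and $\cX:=\{x\in\cX_0:L<|x|\le10L\}$. Condition (G) holds. Indeed, a non-centre in $A$ has a neighbour $x\in\cX_0$ with $|x|>L$, but none with $|x|>10L$; and the neighbours of a centre lie outside $\Lambda(L)$. The latter fact also shows that the variables in $A$ are independent of $\cF_L$. Under $\mu_{\rm in}$ the matrix of the network is
\begin{equation}\label{muin}
K^L+D\,,
\end{equation}
where $D$ is real symmetric, is supported on the edges between sites outside $\Lambda(L)$, and satisfies $\E[D_{xy}^4|\cF_L]\le C$. All these sites are open.

\begin{proposition}\label{prop:annulus}
For each $\varepsilon>0$ there is an $L_0$, depending only on $\varepsilon,W,\alpha,\beta,I$, with the following property. Let $L\ge L_0$, and create a port at the origin by adding to $K^{10L}_{00}$ any $\cF_L$-measurable number with negative imaginary part. Then $\E[T_0|\cF_L]\le\varepsilon$.
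\end{proposition}
\begin{proof}
Consider an arbitrary sequence $L\to\infty$, together with graphs, laws, energies, values of $K^L$ and ports at the origin. It suffices to show that $\lim_L\E T_0=0$.

By Proposition \ref{prop:ohm}, \eqref{initial} and \eqref{muin}, the networks with law $\mu_j^\eta$ form a regular sequence, for any choice of $j$ and $\eta$ depending on $L$. Take $\eta:=L^{-1/8}$, and let $j_0$ be the last index with $\nu_{j_0}\ge\eta^{1/4}$. In Appendix \ref{app:CT} we show by a Combes--Thomas estimate that
\begin{equation}\label{start}
\mu_{j_0}^\eta\text{ is short-ranged.}
\end{equation}

Any change of law to which \eqref{interp} applies with $\varepsilon/\nu\to0$ leaves all $\avg{\Theta_R}$ unchanged. Indeed, $\Theta_R=\cE(\varphi)-\cE(\psi^R)$, and for both voltages $\E\cE+\cD\le CL^2$.

Close all ports of strength $\eta$ in $A$, and then replace $\bar\rho^\eta$ by $\rho$. The first operation is covered by Proposition \ref{prop:range}, and the second has $\varepsilon/\nu\le\eta^{1/4}$. Hence $\mu_{j_0}^0$ is short-ranged. In the same way, Proposition \ref{prop:range} covers stage (a) of Section \ref{sec:hierarchy}, and stage (b) has $\varepsilon/\nu\to0$ because $j_0\to\infty$. By induction, $\mu^0_{j_0+J}$ is short-ranged for every fixed $J$.

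We have $\nu_{j_0+1}<L^{-1/32}$ and $\nu_{j+1}=\nu_j^{1+1/(2q)}$. Thus there is a $J$, depending only on $q$, such that $\nu_{j_0+J}\le L^{-3}$. The law $\mu^0_{j_0+J}$ is then within $C/L$ of the true law in total variation. If $A$ contains no port, all ports other than the origin have $\varphi=L$, and so $\Theta_R\ge L^2T_0/2$ for $R\le L$. Since $T_0\le1$, under the true law we get $\lim_L\E T_0\le2\avg{\Theta_{M\sqrt L}}$ for every $M$, where the right-hand side refers to $\mu^0_{j_0+J}$. Now let $M\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We keep the notation of Section \ref{sec:annulus} and set $g_L:=-1/G^L_{00}$. By the Ward identity,
\begin{equation}\label{ward}
\sum_{x\notin\Lambda(L)}|G^L_{x0}|^2=|G^L_{00}|^2\im g_L\,.
\end{equation}

\begin{lemma}\label{lem:contraction}
For each $\varepsilon>0$ there is an $L_0$, depending only on $\varepsilon,W,\alpha,\beta,I$, such that for $L\ge L_0$
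\[
\E\bigl[(\im g_{10L})^{1/2}\big|\cF_L\bigr]\le\varepsilon\,(\im g_L)^{1/2}\,.
\]
\end{lemma}
\begin{proof}
All expectations are conditional on $\cF_L$. If $\im g_L=0$, then $G^L\delta_0$ is supported in $\Lambda(L)$, and so $g_{10L}=g_L$. Otherwise set
\[
\gamma:=\frac{g_{10L}-\re g_L}{\im g_L}\,.
\]
We have to show that $\E(\im\gamma)^{1/2}$ is small. We modify the origin in two ways.

First, add $\bar g_L$ to $K^{10L}_{00}$. Then $G_{00}=(\bar g_L-g_{10L})^{-1}$ and $T_0=4\im\gamma/|\gamma+\ii|^2$. By Proposition \ref{prop:annulus},
\begin{equation}\label{gamma1}
\E\frac{\im\gamma}{|\gamma+\ii|^2}\longrightarrow0\qquad\text{uniformly as }L\to\infty\,.
\end{equation}

Second, add $\re g_L$ to $K^{10L}_{00}$ instead. Attach a new site $o$ with $K_{o0}=(\im g_L)^{1/2}$ and $K_{oo}=-\ii\kappa$, where $0<\kappa\le1$, and let it carry \emph{two} ports of strength $\kappa/2$. Then $G_{oo}=(1/\gamma-\ii\kappa)^{-1}$. Take the voltage equal to $1$ at the first of these ports and $0$ everywhere else. Then $\cD=0$ and $\cE=2(1-|S_{11}|^2)$, where $S_{11}-1=S_{12}=\ii\kappa G_{oo}$. Hence
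\[
2\kappa^2|G_{oo}|^2\le\cE\le4\kappa|G_{oo}|\,.
\]

To estimate $G_{oo}$ under $\mu_{\rm in}$, let $\hat G$ be the Green function of $K^L$ with the same modification at the origin. It corresponds to $\gamma=\ii$, so that $|\hat G_{oo}|\le1$. By the Ward identity, the restriction $v$ of $\hat G\delta_o$ to $\Lambda\setminus\Lambda(L)$ has $|v|\le1$. The resolvent expansion of \eqref{muin} to second order gives $|G_{oo}|\le1+|Dv|+|Dv|^2$, which has bounded mean. Thus $\E_{\mu_{\rm in}}\cE\le C\kappa$.

By Proposition \ref{prop:ohm}, under the true law we get $\E\kappa^2|G_{oo}|^2\le C\kappa$. Since $|\gamma|\ge1/\kappa$ implies $\kappa|G_{oo}|\ge1/2$, we conclude that
\begin{equation}\label{gamma2}
\P(|\gamma|\ge1/\kappa)\le C\kappa\,.
\end{equation}
By \eqref{gamma2}, the event $|\gamma|\ge1/\kappa$ contributes at most $C\kappa^{1/2}$ to $\E(\im\gamma)^{1/2}$. For fixed $\kappa$, the contribution of its complement tends to zero by \eqref{gamma1}.
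\end{proof}

\begin{proposition}\label{prop:poly}
If $0,x\in\Lambda\subset\Z^2$, then $\E|(H-E)^{-1}_{x0}|^{1/12}\le C|\Lambda|^{1/2}(1+|x|)^{-4}$.
\end{proposition}
\begin{proof}
We may restrict to the connected component of the origin. Take $\varepsilon=10^{-48}$ in Lemma \ref{lem:contraction}. By Lemma \ref{lem:apriori} we may assume $|x|>L_0+W$. The Schur complement formula at the origin, together with Lemma \ref{lem:apriori}, gives $\E|g_{L_0}|^{1/2}\le C$. Hence $\E(\im g_L)^{1/2}\le CL^{-48}$ for $L=10^kL_0$.

Take the largest such $L$ with $L+W<|x|$. The matrix $X:=K^L-(H-E)$ is supported outside $\Lambda(L)$. The resolvent identity and \eqref{ward} yield
\[
|(H-E)^{-1}_{x0}|\le(\im g_L)^{1/2}\,\Xi\,,\qquad\Xi:=|G^L_{00}|\Bigl(1+\sum_{v,w}|(H-E)^{-1}_{xv}||X_{vw}|\Bigr)\,.
\]
By H\"older's inequality and Lemma \ref{lem:apriori} we have $\E\,\Xi^{1/6}\le C|\Lambda|$. Moreover, $\E(\im g_L)^{1/12}\le CL^{-8}$. The claim follows by Cauchy--Schwarz.
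\end{proof}

Proposition \ref{prop:poly} holds for every principal submatrix of $H$, with the same constant. Theorem \ref{thm:main} and Corollary \ref{cor} now follow by the fractional moment method \cite{Aiz,ASFH}. Since the hopping terms are random and unbounded, we give the details in Appendix \ref{app:FM}.

\appendix

\section{Proof of \eqref{start}}\label{app:CT}

We adapt the argument of Combes and Thomas \cite{CT}. Normalize $|h|=1$ at the centres. Among the edges not contained in $\{|x|\le2L\}$, call an edge \emph{bad} if $|K_{xy}|>1/\eta$, or if one of its ends is a centre with $|K_{xx}|<\eta$. At a centre, the part of $\mu_{j_0}^\eta$ with real $K_{xx}$ is dominated by $\rho$. Hence each edge is bad with probability at most $C\eta$, by (A1) and (A2). These events are independent for edges at mutual distance greater than $2W$, and only $O(L^2)$ edges can be bad. Thus, with probability $1-O(L^{-5})$, all clusters of bad edges have diameter at most $C$. On the complementary event we use $\Theta_R\le CL^4$.

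Give length $0$ to the bad edges and to the edges in $\{|x|\le2L\}$, and length $1$ to the others. On the above event, the resulting path distance satisfies $|\varphi_a-\varphi_b|\le C(1+\operatorname{dist}(a,b))$.

Fix a port $a$. Set $u:=\sqrt{y_a}\,G\delta_a$ and $\chi_x:=\exp(c_0\eta^2\operatorname{dist}(a,x))$. Taking the imaginary part of $\langle\chi u,Ku\rangle$, we get
\[
\sum_x\chi_xy_x|u_x|^2\le1+\sum_{x\sim x'}|\chi_x-\chi_{x'}||K_{xx'}||u_x||u_{x'}|\,,
\]
where $y_x=0$ at sites without a port. Only edges of length one contribute to the last sum. Each of their ends is either a port of strength at least $\eta$, or a centre $x$ with $|u_x|^2\le\eta^{-2}\sum_{x'\sim x}|u_{x'}|^2$ whose neighbours are such ports. Hence the last sum is at most $Cc_0\sum_x\chi_xy_x|u_x|^2$. For small $c_0$ we obtain $\sum_{b\ne a}\chi_bp_{ab}\le8$.

A pair of ports with $\varphi_a\ne\varphi_b$ has one member in $\{|x|<5L\}$. Therefore the pairs with $|\varphi_a-\varphi_b|\ge L^{1/3}$ contribute at most $CL^4\exp(-cL^{1/12})$ to $\Theta_{\sqrt L}$. The other pairs contribute at most $L^{-1/3}\cE$. Thus $\avg{\Theta_{\sqrt L}}=0$. \qed

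\section{From polynomial to exponential decay}\label{app:FM}

Set $s:=1/12$. For $B\subset\Lambda$, write $G_B$ for the inverse of the restriction of $H-E$ to $B$. Let $\mathfrak f(r)$ be the supremum of $\E|G_\Lambda(x,y)|^s$ over all models with the given $W,\alpha,\beta,I$, all $E\in I$, and all $|x-y|\ge r$. By Lemma \ref{lem:apriori}, $\mathfrak f$ is bounded.

Let $|x-y|\ge r>2(n+2W)$. Let $B$ and $B'$ be the intersections of $\Lambda$ with the balls around $x$ of radii $n$ and $n+W$. On a torus, too, these may be identified with subsets of $\Z^2$. Two applications of the resolvent identity give
\[
G_\Lambda(x,y)=\sum G_B(x,v)\,H_{vv'}\,G_\Lambda(v',w)\,H_{ww'}\,G_{\Lambda\setminus B'}(w',y)\,,
\]
where $v\in B$, $v',w\in B'\setminus B$ and $w'\notin B'$. There are at most $Cn^2$ nonzero terms. Only the middle factor depends on $H_{v'v'}$ and $H_{ww}$, and we average it over these entries using Lemma \ref{lem:apriori}. The other four factors are independent. By Proposition \ref{prop:poly},
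\[
\mathfrak f(r)\le Cn^2\cdot n\cdot n^{-4}\,\mathfrak f(r-n-2W)\,.
\]
Choosing $n$ large and iterating proves \eqref{main1}.

For \eqref{main2} let $x\ne y$, and set $\phi(\lambda):=-\sum_{v\sim x}H_{xv}(H^{(x)}-\lambda)^{-1}_{vy}$, where $H^{(x)}$ is $H$ with $x$ deleted. This function does not depend on $H_{xx}$, and almost surely $u_\lambda(y)=\phi(\lambda)u_\lambda(x)$ whenever $u_\lambda(x)\ne0$. Since $\sum_\lambda u_\lambda(y)^2=1$, H\"older's inequality gives
\[
\sum_{\lambda\in I}|u_\lambda(x)u_\lambda(y)|\le\Bigl(\sum_{\lambda\in I}u_\lambda(x)^2|\phi(\lambda)|^s\Bigr)^{1/(2-s)}\,.
\]
By the spectral averaging identity, the integral of the spectral measure of $\delta_x$ over $H_{xx}\in\R$ is Lebesgue measure. Hence the sum on the right has mean at most $\beta\int_I\E|\phi(\lambda)|^s\,\dd\lambda$. Applying \eqref{main1} to $H^{(x)}$ proves \eqref{main2}, and with it Theorem \ref{thm:main}.

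For Corollary \ref{cor} (i), apply \eqref{main2} with $I=[-M,M]$, and use $\E\|\mathbf 1_{\R\setminus I}(H)\delta_0\|^2\le M^{-2}\E(H^2)_{00}$.

For (ii), the Borel--Cantelli lemma gives $|H_{xy}|=O(1+|x|)$ almost surely. Hence $H$ is essentially self-adjoint on the finitely supported vectors, and its restrictions to growing boxes converge to it in the strong resolvent sense. By lower semicontinuity and \eqref{main2}, for open $I$ the total variation on $I$ of the spectral measure of the pair $\delta_x,\delta_y$ has mean at most $C\ee^{-c|x-y|}$. By the RAGE theorem the spectrum in $I$ is pure point (see \cite[Chapter 7]{AW}). The same bound shows that the projection of each $\delta_x$ onto each eigenspace decays exponentially. Gram--Schmidt orthogonalization of these projections gives the claimed basis. \qed

\end{document}
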